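\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\rb}{\bar\rho}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Li}{\operatorname{Li}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\be}{\mathbf e}
\newcommand{\T}{\mathsf T}

\title{Completeness of the Bethe Ansatz and the Spectral Gap\\ for PushASEP on the Ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

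\begin{document}
\maketitle

\begin{abstract}
We prove that the Bethe Ansatz for the PushASEP on a ring is complete for every ring size, every particle number and every fugacity $\zeta$ with $|\zeta|\ge1$. This was known for generic $\zeta$, which left out the Markov generator itself. In particular, the generator of the periodic TASEP is diagonalizable. The range is optimal, since Jordan blocks occur at fugacities that tend to $1$ from below. We then prove that the spectral gap is asymptotic to an explicit multiple of $L^{-3/2}$. For the TASEP, the constant is the one predicted by Gwa and Spohn.
\end{abstract}

\section{Introduction}

\subsection{Description of the model}

Fix integers $1\le N<L$ and rates $p,q\ge0$ with $p+q=1$. The \emph{PushASEP}, defined on $\mathbb Z$ by Borodin and Ferrari \cite{BF}, has the following version on $\mathbb Z/L\mathbb Z$. There are $N$ particles on distinct sites, each with two independent exponential clocks.
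\begin{itemize}
\item At rate $p$, the particle steps to the right, provided that site is empty.
\item At rate $q$, the particle steps to the left, together with the contiguous block of particles on its left.
\end{itemize}
The case $q=0$ is the TASEP. The state space is $\cX=\{X\in\mathbb Z^N:0\le x_1<\dots<x_N<L\}$, and we write $|X|=x_1+\dots+x_N$. Let $Q(t)$ be the total signed displacement of the particles up to time $t$. For a \emph{fugacity} $\zeta\in\mathbb C^*$, set
\[
g(Y,X;\zeta;t)=\mathbb E_Y\big[\zeta^{Q(t)}\one(X(t)=X)\big]=e^{t\cH_\zeta}(X,Y).
\]
Here $\cH_\zeta$ is the forward generator in which each jump of total displacement $k$ receives the weight $\zeta^k$. Thus $\cH_1$ is the Markov generator.

\subsection{Background and literature}

Prolhac's derivation \cite{P16} of the current fluctuations of the periodic TASEP rests on two hypotheses: that the Bethe functions form a basis, and that the slow modes are finite excitations of the stationary state. The first is recorded as an open problem in \cite{P13}.

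Li and Saenz \cite[Theorems 1.2 and 3.1]{LS} expanded $g$ in Bethe functions for all but finitely many $\zeta$ on the unit circle. Their argument does not locate the exceptions. At $\zeta=1$ they obtain the expansion under the hypothesis that the solutions of the Bethe equations are simple \cite[Remark 3.4 and Corollary 3.5]{LS}. Iwao and Motegi \cite{IM} proved that these equations have $\binom LN$ solutions counted with multiplicity, and deduced that there are exactly $\binom LN$ for generic fugacity. The results of \cite{BDS,I} on the periodic ASEP also concern generic parameters. To our knowledge, simplicity at $\zeta=1$ has remained open.

The spectral gap of the TASEP was computed by Gwa and Spohn \cite{GS} at half filling, and by Kim \cite{K} and Golinelli and Mallick \cite{GM} at general density. Higher eigenvalues are treated in \cite{P14}. These calculations evaluate selected solutions of the Bethe equations and assume that no other eigenvalue is closer to the imaginary axis. The analysis of other fugacities in \cite{TX} also makes assumptions on the selection of roots. On the rigorous side, the mixing time of the TASEP is known to have order $L^{3/2}$ \cite{SS}, and the scaling limit of the height function is known \cite{BL,BLL,ACS}. We know of no earlier proof of the asymptotic formula for the gap.

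\subsection{New results}

Put $M=L-N$, $\rho=N/L$, $\rb=1-\rho$, and
\[
f(w)=w^M(1-w)^N,\qquad z_c=f(\rb),\qquad \chi(w)=1-w^{-1}.
\]
For $z\ne0$, let $\cQ(z)$ be the multiset of the $L$ roots of $f(w)=z$. They are distinct unless $z=z_c$. For an $N$-element sub-multiset $S=\{w_1,\dots,w_N\}$ of $\cQ(z)$, define
\begin{gather*}
\kappa_S=-z\prod_{w\in S}\frac{w}{w-1},\qquad
\Delta_S=1-\sum_{w\in S}\frac1{Lw-M},\qquad
E_S=\sum_{w\in S}\Big(pw+\frac qw-1\Big),\\
u_S(X)=\det\big[\chi(w_j)^{-i}w_j^{-x_i}\big]_{i,j=1}^N,\qquad
v_S(Y)=\det\big[\chi(w_j)^{i}w_j^{y_i}\big]_{i,j=1}^N .
\end{gather*}
The Bethe equations, in the decoupled form of \cite{GS,LS}, read $\kappa_S=\zeta^L$. We call a solution $S$, for any $z\neq0$, a \emph{Bethe state}, and denote the set of Bethe states by $\cR(\zeta)$.

\begin{theorem}\label{t:main}
Let $1\le N<L$ and $|\zeta|\ge1$.
\begin{enumerate}
\item[(a)] There are exactly $\binom LN-\one(\zeta^L=1)$ Bethe states. Each consists of $N$ distinct roots different from $\rb$, and satisfies $\re\Delta_S>0$.
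\item[(b)] The functions $\zeta^{|X|}u_S(X)$, $S\in\cR(\zeta)$, together with $\zeta^{|X|}$ when $\zeta^L=1$, form a basis of eigenvectors of $\cH_\zeta$. Their eigenvalues are $E_S$ and $0$, respectively.
\item[(c)] For all $X,Y\in\cX$ and $t\ge0$,
\begin{equation}\label{e:main}
g(Y,X;\zeta;t)=\zeta^{|X|-|Y|}\Bigg[\frac{\one(\zeta^L=1)}{\binom LN}
+\sum_{S\in\cR(\zeta)}\frac{u_S(X)v_S(Y)}{\Delta_S}\,e^{tE_S}\prod_{w\in S}\frac{w-1}{Lw-M}\Bigg].
\end{equation}
\end{enumerate}
\end{theorem}

\begin{corollary}
On every ring, the Markov generators of the TASEP and of the PushASEP are diagonalizable, in a basis that does not depend on $p,q$. The transition probability is given by \eqref{e:main} with $\zeta=1$.
\end{corollary}

\begin{remark}
The exceptional set in \cite[Theorem 1.2]{LS} is therefore empty, and the hypothesis of \cite[Corollary 3.5]{LS} always holds. To compare formulas, note that our $z$ is their $(-1)^Nz^L$. Their coefficient $1/(L\Delta_S)$ has to be counted once for each of the $L$ values of their variable, and summing over the orderings of $S$ produces $v_S$. We also keep the factor $\zeta^{|X|-|Y|}$ in the stationary term.
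\end{remark}

The remaining results concern $L\to\infty$, with $p,q$ fixed and $\rho$ converging to a point of $(0,1)$. Set
\[
\sigma=\sqrt{\rho\rb},\quad r=p+\frac q{\rb^3},\quad
A_1=-\frac{\Li_{3/2}}{\sqrt{2\pi}},\quad A_2=-\frac{\Li_{5/2}}{\sqrt{2\pi}},\quad
a_\mu(\eta)=\Big(\sqrt{\mu^2+\eta^2}-\mu\Big)^{1/2}.
\]
Let $\mu_1$ be the unique real solution of $A_1(-e^\mu)=2a_\mu(\pi)$ (see Appendix \ref{a:min}), and let
\[
\Lambda=4\mu_1a_{\mu_1}(\pi)+\tfrac43a_{\mu_1}(\pi)^3-A_2(-e^{\mu_1}).
\]
Numerically $\Lambda\approx13.018$, twice the half-filling constant $6.509$ of \cite{GS,GM}. The \emph{spectral gap} is the minimum of $-\re E$ over the nonzero eigenvalues $E$ of $\cH_1$.

\begin{theorem}\label{t:gap}
The spectral gap equals $(\Lambda+o(1))\,r\sigma L^{-3/2}$.

Moreover, for each $K>0$ there is $C_K$ such that the following holds for large $L$. Every $S\in\cR(1)$ with $-\re E_S\le KL^{-3/2}$ is obtained from the $N$ roots of largest modulus in its set $\cQ(z)$ by exchanging at most $C_K$ roots, all within distance $C_KL^{-1/2}$ of $\rb$.
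\end{theorem}

The second assertion is the finite-excitation hypothesis of \cite{P16} at the level of eigenvalues. We do not estimate the coefficients in \eqref{e:main}, so we make no new claim about current fluctuations. Our last result shows that the condition $|\zeta|\ge1$ cannot be relaxed to $|\zeta|\ge1-\delta$ for any fixed $\delta>0$.

\begin{theorem}\label{t:sharp}
For large $L$ there is a real $\zeta_L<1$ with $1-\zeta_L=O(L^{-3/2})$ such that $\cH_{\zeta_L}$ is not diagonalizable.
\end{theorem}

The main new step is the inequality $\re\Delta_S>0$. Among the subsets of $\cQ(z)$, the same one maximizes $|\kappa_S|$ and minimizes $\re\Delta_S$. For that subset, $\log|\kappa_S|$ and $\re\Delta_S$ are integrals of one function against two weights. The function changes sign at most once, and the ratio of the weights is monotone. A similar comparison controls all eigenvalues at once in Theorem \ref{t:gap}.

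\subsection{Outline of the paper}

Section \ref{s:prelim} collects the algebraic facts that we need. Section \ref{s:results} states four propositions and deduces Theorems \ref{t:main} and \ref{t:gap}. Section \ref{s:roots} proves the key inequality, and Section \ref{s:res} contains the residue computation. Section \ref{s:asym} treats large rings and proves Theorem \ref{t:sharp}. The appendices supply two algebraic proofs and solve the limiting minimization problem.

\section{Preliminaries}\label{s:prelim}

\subsection{Definitions and notations}

We use the lifted space $\widehat\cX=\{X\in\mathbb Z^N:x_1<\dots<x_N<x_1+L\}$ and the shift $\T X=(x_2,\dots,x_N,x_1+L)$. Each $\T$-orbit in $\widehat\cX$ meets $\cX$ exactly once. Labels are extended to $\mathbb Z$ by $x_{i+N}=x_i+L$. We abbreviate
\[
W_S(X,Y)=u_S(X)v_S(Y)\prod_{w\in S}\frac{w-1}{Lw-M},
\]
which does not depend on the ordering of $S$.

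Away from $z=0,z_c$, the roots are locally holomorphic in $z$. Logarithmic differentiation gives
\begin{equation}\label{e:deriv}
\frac{f'(w)}{f(w)}=\frac{Lw-M}{w(w-1)},\qquad z\frac{dw}{dz}=\frac{w(w-1)}{Lw-M},\qquad z\frac{d}{dz}\log\kappa_S=\Delta_S .
\end{equation}
So a Bethe state is a simple solution exactly when $\Delta_S\ne0$. Up to explicit factors, $\Delta_S$ is the Gaudin determinant; see \cite[Section 2.2]{P20}.

As $z\to\infty$, we have $\kappa_S\sim-z$ for every $S$. As $z\to0$, there are $M$ roots with $|w|\sim|z|^{1/M}$. The other $N$ roots satisfy
\begin{equation}\label{e:near1}
\chi(w_j)\sim\epsilon\,\omega^j,\qquad \omega=e^{2\pi i/N},\quad \epsilon^N=(-1)^Nz .
\end{equation}
If $S$ contains $k$ roots of the first kind, then
\begin{equation}\label{e:small}
|\kappa_S|\sim|z|^{kL/(NM)},\qquad\text{and }\kappa_S\to1\text{ if }k=0 .
\end{equation}

\subsection{Bethe functions and delta basis}

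The next two lemmas are known. The first is the coordinate Bethe Ansatz \cite[Section 2.3]{LS}, and the second is the case $t=0$ of the transition formula of Baik and Liu \cite{BL}. Short proofs are given in Appendices \ref{a:bethe} and \ref{a:delta}.

\begin{lemma}\label{l:bethe}
We have $u_S(\T X)=\kappa_S^{-1}u_S(X)$. If $\kappa_S=\zeta^L$, then $U(X)=\zeta^{|X|}u_S(X)$ satisfies $\cH_\zeta U=E_SU$. If $\zeta^L=1$, then $\cH_\zeta$ annihilates $X\mapsto\zeta^{|X|}$.
\end{lemma}

\begin{lemma}\label{l:delta}
For $X,Y\in\widehat\cX$, the sum of $W_S(X,Y)$ over all $N$-element subsets $S\subset\cQ(z)$ is a Laurent polynomial in $z$ with constant term $\one(X=Y)$.
\end{lemma}

\section{Results}\label{s:results}

\subsection{Spectral decomposition}

\begin{proposition}\label{p:key}
Let $z\neq0$ and let $S\subset\cQ(z)$ have $N$ elements. If $|\kappa_S|\ge1$, then $z\notin(0,z_c]$ and $\re\Delta_S>0$.
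\end{proposition}

For $|\kappa_S|=1$, the exclusion of the double root also appears in \cite[Appendix F]{LS}.

\begin{proposition}\label{p:res}
If $|\zeta|\ge1$, then $\#\cR(\zeta)=\binom LN-\one(\zeta^L=1)$, and for $X,Y\in\cX$,
\begin{equation}\label{e:identity}
\one(X=Y)=\frac{\one(\zeta^L=1)}{\binom LN}+\sum_{S\in\cR(\zeta)}\frac{W_S(X,Y)}{\Delta_S}.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:main}]
Part (a) is contained in the two propositions. Multiply \eqref{e:identity} by $\zeta^{|X|-|Y|}$, which does not change the left side. This writes every delta function as a combination of the $\binom LN$ functions in (b), so these functions form a basis. They are eigenvectors by Lemma \ref{l:bethe}. Applying $e^{t\cH_\zeta}$ gives (c).
\end{proof}

\subsection{Asymptotic results}

For $\lambda=e^{\mu+i\psi}$ with $0\le\psi\le\pi$, we have
\[
A_1(\lambda)=\frac1\pi\int_0^\infty\log(1-\lambda e^{-s^2/2})\,ds,
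\]
where values on $[1,\infty)$ are limits from above. Inserting a factor $s^2$ gives $A_2$. Define
\[
\Phi(\lambda)=\frac1\pi\int_0^\infty(2\mu-s^2)\log|1-\lambda e^{-s^2/2}|\,ds=\re\big(2\mu A_1(\lambda)-A_2(\lambda)\big).
\]
The following objects describe the excitations studied in \cite{GM,P14}.

\begin{definition}\label{d:lim}
A \emph{limit configuration} consists of such a $\lambda$ and two finite nonempty sets $H,P$ of equal size, subject to three conditions. Their disjoint union is contained in the multiset of zeros of $e^{-\xi^2/2}-\lambda$. We have $\re\xi\ge0$ on $H$ and $\re\xi\le0$ on $P$. Finally,
\begin{equation}\label{e:limeq}
A_1(\lambda)=\sum_{\xi\in H}\xi-\sum_{\xi\in P}\xi .
\end{equation}
Its \emph{energy} is $\cE=\Phi(\lambda)+\frac23\sum_{\xi\in H\sqcup P}|\re\xi|^3$.
\end{definition}

\begin{proposition}\label{p:limit}
Write $\cE_L(S)=-L^{3/2}\re E_S/(r\sigma)$ for $S\in\cR(1)$.
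\begin{enumerate}
\item[(a)] The second assertion of Theorem \ref{t:gap} holds.
\item[(b)] If $\cE_L(S_L)$ is bounded above along a sequence of Bethe states, then a subsequence converges to the energy of a limit configuration.
\item[(c)] There are Bethe states $S_L$ with $\cE_L(S_L)\to\Lambda$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{p:min}
Every limit configuration has energy at least $\Lambda$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:gap}]
The chain is irreducible, so $0$ is a simple eigenvalue. By Theorem \ref{t:main}, the other eigenvalues are the $E_S$ with $S\in\cR(1)$. Proposition \ref{p:limit}(c) gives $\limsup_L\min_S\cE_L(S)\le\Lambda$. Part (b), applied to minimizers, and Proposition \ref{p:min} give $\liminf_L\min_S\cE_L(S)\ge\Lambda$. The second assertion is part (a).
\end{proof}

\section{Location of Bethe roots}\label{s:roots}

\subsection{A separating curve}

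We use a curve on which $f$ is real, with a parametrization familiar from the Fuss--Catalan densities \cite{HM}. For $|\phi|<\pi$, let
\[
\gamma(\phi)=e^{i\rho\phi}\frac{\sin\rb\phi}{\sin\phi},\qquad\text{so that}\qquad
1-\gamma(\phi)=e^{-i\rb\phi}\frac{\sin\rho\phi}{\sin\phi}.
\]
Since $M\rho=N\rb$, the function $F(\phi)=f(\gamma(\phi))$ is positive and even. Recall that $\log(\phi/\sin\phi)=\sum_{k\ge1}c_k\phi^{2k}$ with $c_k>0$ and $c_1=1/6$. Hence $|\gamma|$ and $|1-\gamma|$ increase strictly on $[0,\pi)$, from $\rb$ and $\rho$ respectively to $\infty$. Also,
\begin{equation}\label{e:F}
\log\frac{F(\phi)}{z_c}=L\sum_{k\ge1}c_k\big(1-\rho^{2k+1}-\rb^{2k+1}\big)\phi^{2k}=\frac{L\sigma^2}2\phi^2+\cdots
\end{equation}
has positive coefficients. In particular, $F$ and
\[
m(\phi)=\phi F'(\phi)/F(\phi)
\]
increase strictly on $[0,\pi)$, from $z_c$ and $0$ respectively to $\infty$.

Let $D$ be the set of $w$ such that $|w|=|\gamma(\phi)|$ and $|\arg w|<\rho\phi$ for some $\phi\in(0,\pi)$. Its boundary is the curve $\gamma$, positively oriented when $\phi$ decreases. We have $1\in D$ and $0\notin\overline D$. For $z$ in the connected set $\mathbb C\setminus[z_c,\infty)$, no root of $f=z$ lies on $\gamma$. So $D$ contains exactly $N$ roots, as it does for $z=0$. Call this set $S_+$, and write $\kappa_+,\Delta_+,E_+,W_+$ for the associated quantities.

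Let $\varepsilon(w)=pw+q/w-1$ and
\[
J(\phi)=\im\varepsilon(\gamma(\phi))=p\,\frac{\sin\rho\phi\,\sin\rb\phi}{\sin\phi}-q\,\frac{\sin\rho\phi\,\sin\phi}{\sin\rb\phi}.
\]

\begin{lemma}\label{l:int}
For $z\notin\{0\}\cup[z_c,\infty)$, with the principal logarithm in the integrands,
\begin{gather*}
\Delta_+=-\frac1\pi\int_0^\pi\frac{z\,d\phi}{F-z},\qquad
\log\kappa_+=\frac1\pi\int_0^\pi\log\Big(1-\frac zF\Big)d\phi,\\
E_+=\frac1\pi\int_0^\pi\log\Big(1-\frac zF\Big)J'\,d\phi .
\end{gather*}
Moreover, $\kappa_+=1-\binom LNz+O(z^2)$ as $z\to0$.
\end{lemma}

\begin{proof}
On $\gamma$,
\[
\frac{dw}{w(w-1)}=d\log\frac{1-w}{w}=d\log\frac{\sin\rho\phi}{\sin\rb\phi}-i\,d\phi .
\]
The first term contributes nothing against an even function of $\phi$. By \eqref{e:deriv} and the residue theorem,
\[
1-\Delta_+=\frac1{2\pi i}\int_{\partial D}\frac{f}{f-z}\,\frac{dw}{w(w-1)}=\frac1\pi\int_0^\pi\frac{F\,d\phi}{F-z}.
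\]
The contour may be closed at infinity because the integrand is $O(|w|^{-2})$. The second formula follows by integrating in $z$, using \eqref{e:deriv} and \eqref{e:small}. In the same way,
\[
\frac1\pi\int_0^\pi\frac{d\phi}F=\operatorname*{Res}_{w=1}\frac1{f(w)\,w(w-1)}=\binom LN,
\]
which gives the expansion of $\kappa_+$. Finally, since $\varepsilon(1)=0$, we have $E_+=\frac1{2\pi i}\int_{\partial D}\varepsilon\,d\log(1-z/f)$, again with integrand $O(|w|^{-2})$. Integrate by parts and use that $\re\varepsilon(\gamma(\phi))$ is even.
\end{proof}

\subsection{The extremal subset}

Define $\phi_z\in[0,\pi)$ by $F(\phi_z)=\max(|z|,z_c)$, and let $w_z=\gamma(\phi_z)$.

\begin{lemma}\label{l:order}
Let $z\notin\{0\}\cup[z_c,\infty)$. Then $S_+=\{w\in\cQ(z):|w|>|w_z|\}$, and every $N$-element subset $S\subset\cQ(z)$ satisfies
\[
|\kappa_S|\le|\kappa_+|,\qquad\re\Delta_S\ge\re\Delta_+ .
\]
\end{lemma}

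\begin{proof}
On the circle $|w|=|\gamma(\phi)|$ with $\phi>0$, the modulus $|f(w)|$ increases with $|\arg w|$. So a root on this circle lies in $D$ exactly when $|z|<F(\phi)$. This proves the description of $S_+$. On the level set $|f|=|z|$, the quantity $|1-w|$ decreases as $|w|$ increases. Hence $S_+$ maximizes $|\kappa_S|$.

It remains to show that $\nu(w)=\re\frac1{w-\rb}$ is at least as large on $S_+$ as on the other roots. Put $d_0(w)=|w|^2-\rb^2$ and $d_1(w)=|1-w|^2-\rho^2$. Then
\begin{equation}\label{e:d}
2\re(w-\rb)=d_0-d_1,\qquad|w-\rb|^2=\rho d_0+\rb d_1 .
\end{equation}
Suppose that $|z|\le z_c$. On $S_+$ we have $d_0>0$, hence $d_1<0$ and $\nu>0$. The other roots have $|w|\le\rb$, so $\nu\le0$.

Suppose that $|z|>z_c$. Then $d_0(w_z)$ and $d_1(w_z)$ are positive, and \eqref{e:d} gives
\[
\nu(w)-\nu(w_z)=\frac{d_1(w_z)\,[d_0(w)-d_0(w_z)]-d_0(w_z)\,[d_1(w)-d_1(w_z)]}{2|w-\rb|^2|w_z-\rb|^2}.
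\]
Since $w_z$ lies on the level set, the right side has the sign of $|w|-|w_z|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:key}]
For $0<z<z_c$, Lemmas \ref{l:int} and \ref{l:order} give $\log|\kappa_S|\le\frac1\pi\int_0^\pi\log(1-z/F)\,d\phi<0$. The bound decreases in $z$, so by continuity of the roots $|\kappa_S|<1$ at $z=z_c$ as well.

Next let $z\notin[0,\infty)$, and put
\[
k_z(\phi)=\re\frac z{F-z}=\frac{F\re z-|z|^2}{|F-z|^2}.
\]
We have $\partial_\phi\log|1-z/F|=k_zF'/F$. Lemma \ref{l:int} and an integration by parts give
\[
\re\Delta_+=-\frac1\pi\int_0^\pi k_z\,d\phi,\qquad\log|\kappa_+|=-\frac1\pi\int_0^\pi m\,k_z\,d\phi .
\]
If $\re z\le0$, then $k_z<0$, so $\re\Delta_S\ge\re\Delta_+>0$.

If $\re z>0$, define $\phi_*\in[0,\pi)$ by $F(\phi_*)=\max(z_c,|z|^2/\re z)$, and let $m_*=m(\phi_*)\ge0$. Both $k_z$ and $m-m_*$ are negative before $\phi_*$ and positive after it. By Lemma \ref{l:order},
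\begin{equation}\label{e:key}
m_*\re\Delta_S-\log|\kappa_S|\ \ge\ \frac1\pi\int_0^\pi(m-m_*)\,k_z\,d\phi\ >\ 0 .
\end{equation}
This also holds for real $z>z_c$. Indeed, near such a point $S$ moves holomorphically and $m_*$ is continuous, so Fatou's lemma applies to the nonnegative integrand as we approach from non-real $z$. The limiting integrand is still positive almost everywhere. If $|\kappa_S|\ge1$, then \eqref{e:key} forces $\re\Delta_S>0$.
\end{proof}

\section{Contour deformations and residues}\label{s:res}

\begin{proof}[Proof of Proposition \ref{p:res}]
Write $\kappa=\zeta^L$.

\medskip\noindent\textbf{Step 1 (Counting).}
This is the pole count of \cite{IM}, now combined with simplicity. The product $\Pi(z)=\prod_S(1-\kappa/\kappa_S)$, over all $\binom LN$ choices of $S$, is symmetric in the roots. It is holomorphic on $\mathbb C^*$ and tends to $1$ at infinity. By \eqref{e:small} and Lemma \ref{l:int}, $|\Pi(z)|\asymp|z|^{-n}$ as $z\to0$, where
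\[
n=\frac L{NM}\sum_kk\binom Mk\binom N{N-k}-\one(\kappa=1)=\binom LN-\one(\kappa=1).
\]
So $\Pi$ has $n$ zeros in $\mathbb C^*$, with multiplicity. By Proposition \ref{p:key} and \eqref{e:deriv}, no factor vanishes at $z_c$ and each zero of each factor is simple. Hence $\#\cR(\zeta)=n$.

\medskip\noindent\textbf{Step 2 (Poles).}
As in \cite{LS}, consider
\[
\Psi(z)=\sum_{S\subset\cQ(z)}\frac{W_S(X,Y)}{1-\kappa/\kappa_S},
\]
which is single-valued and meromorphic on $\mathbb C\setminus\{0,z_c\}$. By \eqref{e:deriv}, the residues of $\Psi(z)/z$ there add up to $\sum_{S\in\cR(\zeta)}W_S/\Delta_S$.

Near $z_c$, the denominators $1-\kappa/\kappa_S$ stay away from zero, and two roots lie at distance $\asymp|z-z_c|^{1/2}$ from $\rb$. If $S$ contains at most one of them, then $W_S=O(|z-z_c|^{-1/2})$. If it contains both, then $u_S$ and $v_S$ are $O(|z-z_c|^{1/2})$, so $W_S$ is bounded. The singularity at $z_c$ is therefore removable.

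\medskip\noindent\textbf{Step 3 (Large and small circles).}
By Lemmas \ref{l:bethe} and \ref{l:delta}, for $k\in\mathbb Z$ the sum $\sum_S\kappa_S^{-k}W_S(X,Y)=\sum_SW_S(\T^kX,Y)$ has constant term $\one(k=0,\,X=Y)$. On a large circle we expand $(1-\kappa/\kappa_S)^{-1}=\sum_{k\ge0}(\kappa/\kappa_S)^k$. The average of $\Psi$ over that circle is thus $\one(X=Y)$.

For small $z$, \eqref{e:near1} gives $u_{S_+}v_{S_+}\to\det[\omega^{-ij}]\det[\omega^{ij}]=N^N$ and $\prod_{S_+}\frac{w-1}{Lw-M}\sim-zN^{-N}$. So $W_+$ is holomorphic at $0$, with $W_+=-z+O(z^2)$. For $S\ne S_+$, \eqref{e:small} allows the expansion $(1-\kappa/\kappa_S)^{-1}=-\sum_{k\le-1}(\kappa/\kappa_S)^k$. For each $k\le-1$, the sum $\sum_{S\ne S_+}\kappa_S^{-k}W_S$ has zero constant term, because this is true of the full sum and of $\kappa_+^{-k}W_+$. The average of $\Psi$ over a small circle is therefore
\[
\lim_{z\to0}\frac{W_+}{1-\kappa/\kappa_+}=\frac{\one(\kappa=1)}{\binom LN},
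\]
by Lemma \ref{l:int}. The residue theorem between the two circles gives \eqref{e:identity}.
\end{proof}

\section{Spectral gap and asymptotics}\label{s:asym}

In this section $L$ is large, and $c,C>0$ denote constants independent of $L$. Complex conjugation preserves $\cR(1)$ and $\re E_S$, so we may assume $\im z\ge0$. For $z>z_c$ we define $S_+$ as the limit from the upper half-plane. The formulas for $\log\kappa_+$ and $E_+$ persist by continuity. Write
\[
z=z_c\lambda,\qquad\lambda=e^{\mu+i\psi},\qquad R=e^{\mu/L},\qquad H=S_+\setminus S,\qquad P=S\setminus S_+ .
\]

\subsection{An identity for the eigenvalues}

Let $\theta(w)=\log\frac{\rho|w|}{\rb|1-w|}$. On the level set $|f|=|z|$,
\begin{equation}\label{e:theta}
|w|=\rb Re^{\rho\theta},\qquad|1-w|=\rho Re^{-\rb\theta}.
\end{equation}
Put $\theta_z=\theta(w_z)$. Then $\theta\ge\theta_z$ on $S_+$ and $\theta\le\theta_z$ on the other roots. For $\mu\geq0$ this follows from Lemma \ref{l:order}. For $\mu<0$ we have $\theta_z=0$, and we use \eqref{e:theta} together with $|w|>\rb$ on $S_+$ and $|1-w|\ge\rho$ off $S_+$. Consequently,
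\begin{equation}\label{e:cost}
\log|\kappa_+|-\log|\kappa_S|=\sum_H\theta-\sum_P\theta=\sum_{H\cup P}|\theta-\theta_z| .
\end{equation}

Since $2\re w=1+|w|^2-|1-w|^2$ and $\re(1/w)=\re w/|w|^2$, equation \eqref{e:theta} expresses $\re\varepsilon(w)$ as a function of $\theta\in\mathbb R$, with derivative
\[
p\sigma^2R^2\big(\rb e^{2\rho\theta}+\rho e^{-2\rb\theta}\big)+\frac{q\rho}{\rb^2}\big(\rho e^{-2\theta}-R^{-2}e^{-2\rho\theta}\big).
\]
The first term is smallest at $\theta=0$, and the second at $\theta=\log R/\rb$. The sum of the two minima is
\[
\alpha(R)=p\sigma^2R^2-\frac{q\rho}{\rb}R^{-2/\rb}.
\]
The function $\alpha$ is increasing, with $\alpha'(1)=2r\sigma^2$. We can thus write $\re\varepsilon=\mathrm{const}+\alpha(R)\theta+G(\theta)$, where $G$ is nondecreasing and $G(0)=0$. Expanding around the two minima gives $G'(\theta)=2r\sigma^4\theta^2+O(L^{-3/2})$ when $\mu$ and $\sqrt L\,\theta$ are bounded. So, for bounded $\mu$ and $a$,
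\begin{equation}\label{e:G}
G\Big(\frac a{\sigma\sqrt L}\Big)=\frac23r\sigma a^3L^{-3/2}+O(L^{-2}).
\end{equation}
Together with \eqref{e:cost} and Lemma \ref{l:int}, the decomposition of $\re\varepsilon$ gives, for every $S$,
\begin{equation}\label{e:energy}
\alpha(R)\log|\kappa_S|-\re E_S=\Phi_L(z)+\sum_HG(\theta)-\sum_PG(\theta)\ \ge\ \Phi_L(z),
\end{equation}
where
\[
\Phi_L(z)=\alpha(R)\log|\kappa_+|-\re E_+=\frac1\pi\int_0^\pi\log\Big|1-\frac zF\Big|\,\big(\alpha(R)-J'\big)\,d\phi .
\]

\subsection{Estimates on the integrals}

Introduce $s\geq0$ by $F(\phi)=z_ce^{s^2/2}$, and let $R_\phi=(F(\phi)/z_c)^{1/L}=e^{s^2/(2L)}$.

\begin{lemma}\label{l:est}
\begin{enumerate}
\item[(i)] We have $0<\sigma\sqrt L\,d\phi/ds\le1$, and this quantity tends to $1$ for each fixed $s$.
\item[(ii)] $J(\phi)\le\phi\,\alpha(R_\phi^{1/2})$ on $[0,\pi)$.
\item[(iii)] $J'(\phi)=\alpha(1)+r\sigma^4\phi^2+O(\phi^4)$ near $0$, and $|J'(\phi)-\alpha(1)|\le C(R_\phi^2-1)$ on $[0,\pi)$.
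\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{e:F}, $\phi F'/F\ge s^2$ and $F'/F\ge L\sigma^2\phi$. Since $d\phi/ds=sF/F'$, this gives the bound in (i). The limit also follows from \eqref{e:F}.

For (ii), it suffices to check that
\[
\frac{\sin\rho\phi\,\sin\rb\phi}{\sin\phi}\le\sigma^2\phi R_\phi,\qquad
\frac{\sin\rho\phi\,\sin\phi}{\sin\rb\phi}\ge\frac\rho\rb\,\phi R_\phi^{-1/\rb}.
\]
Take logarithms and compare the coefficients of $c_k\phi^{2k}$. The claims reduce to the fact that $1-\rho^{2k}-\rb^{2k}$ and $\rb(1+\rho^{2k}-\rb^{2k})$ are both at most $1-\rho^{2k+1}-\rb^{2k+1}$. The first is clear, and in the second the difference is $\rho-\rho^{2k}$.

The first part of (iii) is a Taylor expansion. The second follows because $R_\phi^2-1\ge\sigma^2\phi^2$, while near $\pi$ we have $R_\phi\asymp(\pi-\phi)^{-1}$ and $J'=O((\pi-\phi)^{-2})$.
\end{proof}

\begin{lemma}\label{l:conv}
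If $\lambda_L\to\lambda\ne0$ in the closed upper half-plane, then
\[
\sigma\sqrt L\log\kappa_+(z_c\lambda_L)\to A_1(\lambda),\qquad\frac{L^{3/2}}{r\sigma}\Phi_L(z_c\lambda_L)\to\Phi(\lambda).
\]
\end{lemma}

\begin{proof}
Change variables to $s$. The functions $\log(1-\lambda_Le^{-s^2/2})$ converge in $L^1(e^{s^2/4}ds)$, because their singularities are logarithmic and their tails are $O(e^{-s^2/2})$. By Lemma \ref{l:est}, $L(\alpha(R)-J')/(r\sigma^2)$ tends pointwise to $2\mu-s^2$ and is bounded by $Ce^{s^2/4}$. Lemma \ref{l:est}(i) and dominated convergence finish the proof.
\end{proof}

For $\mu>0$, set $s_0=\sqrt{2\mu}$ and $h=\mu-s^2/2$. We will repeatedly use
\begin{equation}\label{e:split}
\Big|\log|1-\lambda e^{-s^2/2}|-h_+\Big|\le\ell(h):=-\log(1-e^{-|h|}),\qquad|h|\ge\tfrac12s_0|s-s_0| .
\end{equation}

\begin{lemma}\label{l:apriori}
Every $S\in\cR(1)$ has $H\ne\emptyset$ and $\mu\ge-C$. If $\mu\ge1$, then
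\[
-\re E_S\ge(c\mu^{5/2}-C\mu)L^{-3/2}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{l:int}, $\im\log\kappa_+\in(-\pi,0)$ unless $z$ is real and less than $z_c$. In that case $\log\kappa_+$ is real and has the sign of $-z$. So $\kappa_+\ne1$, and $H\neq\emptyset$.

Let $\mu<0$. By \eqref{e:theta} and Hoeffding's lemma, every root satisfies $1\le|w|+|1-w|\le Re^{\theta^2/8}$. Hence \eqref{e:cost} and Lemma \ref{l:est}(i) give
\[
2\sqrt{8|\mu|/L}\le\log|\kappa_+|\le\frac1{\pi\sigma\sqrt L}\int_0^\infty e^{-s^2/2}ds .
\]
Thus $\mu\ge-C$.

Now let $\mu\ge1$. Since $1=|\kappa_S|=\prod_S|w|^{1/\rho}$, some root has $|w|\le1$. So $|z|\le2^N$ and $R\le4$. It follows that $\phi_z$ stays away from $\pi$, and then \eqref{e:F} gives $\phi_z^2\ge c\mu/L$. By \eqref{e:energy}, it suffices to bound $\Phi_L$ from below. We split the logarithm as in \eqref{e:split}. Integration by parts and Lemma \ref{l:est}(ii) bound the contribution of $h_+$:
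\begin{align*}
\int_0^{\phi_z}\log\frac{|z|}F\,\big(\alpha(R)-J'\big)\,d\phi
&=\int_0^{\phi_z}\big(\alpha(R)\phi-J\big)\frac{F'}F\,d\phi\\
&\ge\big(\alpha(R)-\alpha(R^{1/2})\big)\frac{L\sigma^2\phi_z^3}3\ \ge\ c\mu^{5/2}L^{-3/2}.
\end{align*}
For the remainder, Lemma \ref{l:est}(iii) and $R_\phi^2=R^2e^{-2h/L}$ give $|\alpha(R)-J'|\le C(\mu+e^{|h|/2})/L$. Also $e^{|h|/2}\ell(h)\le C|h|^{-1/2}e^{-|h|/4}$. By Lemma \ref{l:est}(i) and \eqref{e:split}, the remainder is at most
\[
CL^{-3/2}\int_0^\infty(\mu+e^{|h|/2})\,\ell(h)\,ds\le C\mu L^{-3/2}.\qedhere
\]
\end{proof}

\subsection{Eigenvalues near the imaginary axis}

In the coordinate $w=\rb+\sigma\xi/\sqrt L$, we have, locally uniformly in $\xi$,
\begin{equation}\label{e:local}
\frac{f(w)}{z_c}\to e^{-\xi^2/2},\qquad\sigma\sqrt L\log\frac{\rho w}{\rb(1-w)}\to\xi .
\end{equation}

\begin{proof}[Proof of Proposition \ref{p:limit}]
Suppose that $-\re E_S\le KL^{-3/2}$. By Lemma \ref{l:apriori}, $\mu$ is bounded. Then $\log|\kappa_+|=O(L^{-1/2})$ and $\theta_z=O(\phi_z^2)=O(L^{-1})$. So \eqref{e:cost} shows that $\theta=O(L^{-1/2})$ on $H\cup P$. For these roots, \eqref{e:d} and \eqref{e:theta} give
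\[
|w-\rb|^2=\sigma^2\big[R^2(\rb e^{2\rho\theta}+\rho e^{-2\rb\theta})-1\big]=O(L^{-1}).
\]
By \eqref{e:local} and Hurwitz's theorem, the number of roots in such a disc is bounded. This proves (a).

Pass to a subsequence along which $\lambda$ converges, $|H|$ is constant, and the $\xi$-coordinates of the elements of $H$ and $P$ converge. By Hurwitz's theorem, the limits form a sub-multiset of the zeros of $e^{-\xi^2/2}-\lambda$. Their real parts are the limits of $\sigma\sqrt L\,\theta$, so they have the signs required in Definition \ref{d:lim}. The equation $\kappa_S=1$ says that
\[
\log\kappa_++\sum_P\log\frac{\rho w}{\rb(1-w)}-\sum_H\log\frac{\rho w}{\rb(1-w)}\in2\pi i\mathbb Z .
\]
The left side tends to $0$, so it vanishes for large $L$. Lemma \ref{l:conv} and \eqref{e:local} now give \eqref{e:limeq}. Finally, \eqref{e:energy}, \eqref{e:G} and Lemma \ref{l:conv} show that $\cE_L(S)\to\cE$. This proves (b).

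For (c), work near $\lambda_1=-e^{\mu_1}$. Let $\xi_\pm(\lambda)$ be the holomorphic solutions of $e^{-\xi^2/2}=\lambda$ that equal $\sqrt{-2\mu\pm2\pi i}$ at $\lambda=-e^\mu$. Their real parts there are $a_\mu(\pi)>0$. Form $S$ from $S_+$ by removing the root near $\xi_+$ and adding the root near $-\xi_-$. Then
\[
\sigma\sqrt L\log\kappa_S\to A_1(\lambda)-\xi_+(\lambda)-\xi_-(\lambda)
\]
uniformly near $\lambda_1$. On the negative axis the limit equals $A_1(-e^\mu)-2a_\mu(\pi)$, so it is nonconstant and vanishes at $\lambda_1$. Hurwitz's theorem provides Bethe states with $\lambda\to\lambda_1$. As in (b), their scaled energies tend to $\Phi(\lambda_1)+\frac43a_{\mu_1}(\pi)^3=\Lambda$.
\end{proof}

\subsection{Jordan blocks inside the unit disc}

\begin{proof}[Proof of Theorem \ref{t:sharp}]
Let $\lambda=e^{\mu}$ with $\mu$ in a compact subset of $(-\infty,0)$, and let $\xi=\sqrt{-2\mu+4\pi i}$. Form $S$ from $S_+$ by replacing the roots near $\xi,\bar\xi$ with those near $-\xi,-\bar\xi$. This set is closed under conjugation, $\kappa_S>0$, and uniformly in $\mu$,
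\[
\sigma\sqrt L\log\kappa_S\to A_1(e^\mu)-4a_\mu(2\pi)<0 .
\]
The limit tends to $-\infty$ as $\mu\to-\infty$. Its derivative tends to $-\infty$ as $\mu\uparrow0$, because $\Li_{1/2}(e^\mu)\to\infty$. So on a suitable compact interval it is larger at an interior point than at both ends. For large $L$, $\kappa_S$ therefore has a critical point $z_0$, at which $\Delta_S=0$ and $-\log\kappa_S\asymp L^{-1/2}$. Set $\zeta_L=\kappa_S(z_0)^{1/L}$.

Let $E^{\rm T}=\sum_S(w-1)$ and $E^{\rm P}=\sum_S(w^{-1}-1)$. From \eqref{e:deriv} and partial fractions,
\[
z\partial_zE^{\rm T}=\frac{E^{\rm T}}L+\sigma^2\Delta_S,\qquad z\partial_zE^{\rm P}=-\frac{E^{\rm P}}M-\frac NM\Delta_S .
\]
Apply \eqref{e:energy}, \eqref{e:G} and Lemma \ref{l:conv}, first with $p=1$ and then with $q=1$. This gives $E^{\rm T}=\sigma^2\log\kappa_S+O(L^{-3/2})$ and $E^{\rm P}=-(\rho/\rb)\log\kappa_S+O(L^{-3/2})$. Hence, at $z_0$,
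\[
z\partial_zE_S=r\sigma^2L^{-1}\log\kappa_S+O(L^{-5/2})\ne0 .
\]
Now differentiate the identity $\cH_\zeta U=E_SU$ of Lemma \ref{l:bethe} in $z$, with $\zeta=\kappa_S(z)^{1/L}$. Since $\partial_z\zeta=0$ at $z_0$, we get $(\cH_{\zeta_L}-E_S)\,\partial_zU=(\partial_zE_S)\,U$. Finally, $U\neq0$, because $u_S(0,1,\dots,N-1)=\det[w_j(w_j-1)^{-i}]$ is a nonzero multiple of a Vandermonde determinant. So $\cH_{\zeta_L}$ has a nontrivial Jordan block.
\end{proof}

\appendix

\section{Bethe functions, proof}\label{a:bethe}

\begin{proof}[Proof of Lemma \ref{l:bethe}]
Regard $u=u_S$ as a function on $\mathbb Z^N$. On $\cQ(z)$ we have $\chi^Nw^L=(-1)^Nz$. Extracting $\chi(w_j)$ from column $j$ and permuting the rows cyclically gives
\[
u(\T X)=-z^{-1}\prod_j\chi(w_j)\,u(X)=\kappa_S^{-1}u(X).
\]
Let $\be_i$ be the unit vectors, indexed modulo $N$. If $x_{i+1}=x_i$, then $u(X)-u(X+\be_{i+1})$ is a determinant with two equal rows. So
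\begin{equation}\label{e:bc}
u(X)=u(X+\be_{i+1})\quad\text{whenever }x_{i+1}=x_i .
\end{equation}
The case $i=N$ follows from the shift relation.

When $\kappa_S=\zeta^L$, the function $U$ is $\T$-invariant, and $\zeta^{-|X|}\cH_\zeta U(X)$ equals
\[
p\sum_{i=1}^N\big[u(X-\be_i)\one(x_i-x_{i-1}>1)-u(X)\one(x_{i+1}-x_i>1)\big]
+q\sum_{i=1}^N\big[u(X+\be_i+\dots+\be_{j(i)})-u(X)\big].
\]
Here $j(i)\geq i$ labels the last particle of the block containing particle $i$. By \eqref{e:bc}, $u(X-\be_i)=u(X)$ when $x_i-x_{i-1}=1$, so the indicators can be dropped. Repeated use of \eqref{e:bc} also gives $u(X+\be_i+\dots+\be_{j(i)})=u(X+\be_i)$. Since $\sum_iu(X\mp\be_i)=u(X)\sum_jw_j^{\pm1}$, the expression equals $E_Su(X)$. The same computation with $u\equiv1$ proves the last claim.
\end{proof}

\section{Delta basis, proof}\label{a:delta}

\begin{proof}[Proof of Lemma \ref{l:delta}]
For integers $a,b$, let $B(a,b)=\frac1{2\pi i}\oint_{|w|=2}\chi^aw^b\frac{dw}w$. This vanishes if $b<0$ or if $0\le a<b$, and $B(0,b)=\one(b=0)$. We claim that
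\begin{equation}\label{e:trace}
\sum_{w\in\cQ(z)}\chi^aw^b\frac{w-1}{Lw-M}=\sum_{n\in\mathbb Z}\big((-1)^Nz\big)^nB(a-nN,b-nL),
\end{equation}
where the right side is a finite sum. The left side is the sum of the residues of $\chi^aw^{b-1}f/(f-z)$ on $\cQ(z)$. Write it as an integral over a large circle minus integrals over small circles around $0$ and $1$. Expanding in $z/f$ on the large circle and in $f/z$ on the small ones gives \eqref{e:trace}.

By the Cauchy--Binet formula, $\sum_SW_S$ is the determinant with entries \eqref{e:trace} at $a=j-i$, $b=y_j-x_i$. Its constant term is a signed sum of the products
\[
\prod_{j=1}^NB\big(j-\tau(j),\,y_j-x_{\tau(j)}\big),
\]
over the bijections $\tau$ of $\mathbb Z$ with $\tau(j+N)=\tau(j)+N$ and $\sum_{j=1}^N(\tau(j)-j)=0$. The identity contributes $\one(X=Y)$.

If $\tau$ is not the identity, pick $j$ with $\tau(j)>j$. The net flux $\#\{i\le n:\tau(i)>n\}-\#\{i>n:\tau(i)\le n\}$ does not depend on $n$. Its sum over a period is $\sum_{i=1}^N(\tau(i)-i)$, so it is zero. Hence there is $k>j$ with $\tau(k)\le j$. The factors above are periodic in their index. If those indexed by $j$ and $k$ were both nonzero, then
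\[
y_k\le x_{\tau(k)}+k-\tau(k)\le x_j+k-j<x_{\tau(j)}+k-j\le y_j+k-j\le y_k,
\]
which is impossible.
\end{proof}

\section{The lowest limit configuration}\label{a:min}

\begin{proof}[Proof of Proposition \ref{p:min}]
Always $\re A_1(\lambda)\le A_1(-e^\mu)\le e^\mu/\sqrt{2\pi}$, and $A_1(-e^\mu)$ increases with $\mu$. For $\mu>0$, with $s_0$ and $h$ as in \eqref{e:split}, we also have
\begin{gather}
\frac{s_0^3}{3\pi}\le A_1(-e^\mu)\le\frac{s_0^3}{3\pi}+\frac\pi{3s_0},\qquad-s_0-\sqrt{\pi/8}\le\im A_1(\lambda)\le0,\label{e:B1}\\
\Phi(\lambda)\ge\frac{4s_0^5}{15\pi}-\frac{16}{\pi s_0},\qquad\Phi(-e^\mu)\le\frac{4s_0^5}{15\pi}+\frac{2s_0}{\pi e}.\label{e:B2}
\end{gather}
The terms in $s_0^3$ and $s_0^5$ are the contributions of $h_+$. For $\lambda<0$ the remainder in \eqref{e:split} is $\log(1+e^{-|h|})$. The error terms then follow from $|h|\ge s_0|s-s_0|/2$ and, in order of appearance,
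\[
\int_0^\infty\log(1+e^{-v})\,dv=\frac{\pi^2}{12},\qquad|h|\,\ell(h)\le e^{-|h|/2},\qquad h\log(1+e^{-|h|})\le e^{-1}\one(h>0).
\]
For the imaginary part, the argument of $1-\lambda e^{-s^2/2}$ lies in $[-\pi,0]$. For $s>s_0$ it has modulus at most $\arcsin e^h\le\frac\pi2e^{-(s-s_0)^2/2}$. Note also that $\im A_1(\lambda)=-s_0$ when $\psi=0$.

\medskip\noindent\textbf{Step 1 ($\Lambda<17$).}
The function $A_1(-e^\mu)-2a_\mu(\pi)$ is strictly increasing and is negative at $\mu=0$. At $s_0=11/4$ it is positive, since there $s_0^3/(3\pi)>2.2$ and $2a_\mu(\pi)<2.14$. So $\mu_1$ exists, is unique, and satisfies $0<\sqrt{2\mu_1}<11/4$. By \eqref{e:B1} and \eqref{e:B2} at $s_0=11/4$, we get $2a_{\mu_1}(\pi)<2.6$ and $\Phi(-e^{\mu_1})<14$. Thus $\Lambda<14+\frac43(1.3)^3<17$.

If $\mu\ge9/2$, then \eqref{e:B2} gives $\cE\ge\Phi(\lambda)>18$. From now on $\mu<9/2$. Then \eqref{e:B1} at $s_0=3$ gives $\re A_1(\lambda)<3.3$.

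\medskip\noindent\textbf{Step 2 ($\mu>1/2$).}
The zeros of $e^{-\xi^2/2}-\lambda$ come in pairs $\pm(a+ib)$, one pair for each $\eta\in-\psi+2\pi\mathbb Z$, with
\[
ab=\eta,\qquad b^2=a^2+2\mu,\qquad|a|=a_\mu(\eta).
\]
The function $a_\mu(\eta)$ decreases in $\mu$ and increases in $|\eta|$. By \eqref{e:limeq},
\[
\re A_1(\lambda)=\sum_{H\sqcup P}|\re\xi|\ge2a_\mu(\psi).
\]
Suppose that $\mu\le1/2$. If $\psi\le1/2$, then $|\lambda|<2\cos\psi$. So $|1-\lambda e^{-s^2/2}|<1$ for all $s$, and $\re A_1(\lambda)<0$, a contradiction. If $\psi>1/2$, then $2a_\mu(\psi)>0.9>e^{1/2}/\sqrt{2\pi}$, again a contradiction. Hence $1<s_0<3$.

\medskip\noindent\textbf{Step 3 ($|H|=|P|=1$).}
The function $a_*=a_{9/2}$ is the inverse of $a\mapsto a\sqrt{a^2+9}$ on $[0,\infty)$. It is therefore concave there, with $a_*(0)=0$, and
\[
a_*(\pi)>0.99,\qquad a_*(2\pi)>1.79,\qquad a_*(3\pi)>2.43 .
\]
Four or more zeros would give $\re A_1(\lambda)\ge2a_*(\psi)+2a_*(2\pi-\psi)\ge2a_*(2\pi)>3.5$, which is impossible.

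\medskip\noindent\textbf{Step 4 (Identification).}
Equation \eqref{e:limeq} now reads $A_1(\lambda)=(a+ib)+(a'+ib')$, a sum of two zeros with $a,a'\ge0$. Put $\eta=ab$ and $\eta'=a'b'$. We have $|b|,|b'|\ge s_0$, whereas $-2s_0<b+b'\le0$ by \eqref{e:B1}. So we may assume $0<b\le-b'$. Then $a\le a'$ and $0\le\eta\le-\eta'$.

If $\eta=0$, then $\psi=0$, $b=s_0$ and $b+b'=-s_0$. This gives $a'=\sqrt3\,s_0$. But \eqref{e:B1} gives $\re A_1(\lambda)<1.2\,s_0$ for $1\le s_0\le3$, a contradiction. Hence $\eta\ge2\pi-\psi\ge\pi$.

If $-\eta'\ge2\pi+\psi$, then concavity gives
\[
a+a'\ge a_*(2\pi-\psi)+a_*(2\pi+\psi)\ge a_*(\pi)+a_*(3\pi)>3.4,
\]
which is impossible. So $-\eta'=\psi$, and $\pi\le\eta\le\psi\le\pi$. We conclude that $\lambda=-e^\mu$ and $a=a'=a_\mu(\pi)$. Equation \eqref{e:limeq} then gives $\mu=\mu_1$, and $\cE=\Lambda$.
\end{proof}

\end{document}
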